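\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\V}{\mathbb{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\pt}{\mathrm{pt}}

\title{Middle convolution beyond rigid local systems}
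\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the projective line with finitely many points removed. We determine, in every rank, which irreducible local systems on $X$ arise from unitary ones by iterated middle convolution. They are exactly the complex variations of Hodge structure whose adjoint parabolic cohomology has type $(1,0)+(0,1)$. When this cohomology vanishes, the statement is Katz's theorem on rigid local systems. In rank two it is the mechanism behind the Lam--Landesman--Litt classification of finite braid group orbits. We deduce that every relative character variety of $X$ with generic elliptic boundary classes is isomorphic, via middle convolution, to one with unitary points. We also give a criterion for arising from a finite group, and a dichotomy for finite braid group orbits of geometric origin in rank three.
\end{abstract}

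\maketitle

\section{Introduction}

Let $D=\{x_1,\dots,x_n\}\subset\mathbb{A}^1_\CC$, with $n\geq 3$, and let $X=\PP^1\setminus D$. A local system of rank $r$ on $X$ amounts to a tuple $(A_1,\dots,A_n)\in\operatorname{GL}_r(\CC)^n$ with
$$A_1\cdots A_n=\operatorname{Id},$$
taken up to conjugation. The braid group acts on these tuples, and its finite orbits describe the algebraic solutions of the Schlesinger equations. A tuple generating a finite group has finite orbit. Middle convolution commutes with the braid action, and turns such tuples into far less obvious examples.

Two theorems show that constructions of this kind can be exhaustive. Katz \cite{katz} proved that middle convolutions and twists reduce any irreducible rigid local system to rank one. Lam, Landesman and Litt \cite{LLL} proved that a Zariski-dense finite orbit in $\operatorname{SL}_2$, with some $A_i$ of infinite order, either is a pullback or comes by middle convolution from a finite group. They asked how much middle convolution explains in higher rank.

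The key step in \cite{LLL} is to show that a certain middle convolution is \emph{unitary}; finiteness then follows from integrality. Our main result says exactly when a local system can be made unitary in this way. There is no restriction on the rank, on the number of punctures, or on the Jordan forms of the $A_i$.

\subsection{Main results}

Let $\xi_i,\xi_i'\in S^1$ for $1\leq i\leq n$, with $\lambda:=\prod\xi_i\neq 1$ and $\prod \xi_i'=\lambda^{-1}$. Let $\mathbb{L},\mathbb{L}'$ be the rank one local systems on $\mathbb{A}^1\setminus D$ with monodromy $\xi_i,\xi_i'$ at $x_i$. If $\V$ is a local system on $X$, then
$$MC_\lambda(\V\otimes\mathbb{L}^{-1})\otimes\mathbb{L}'$$
is again a local system on $X$. We call this a \emph{Katz operation}. Up to twisting and a change of coordinate, it is the middle convolution used in \cite{LLL}. Two irreducible local systems are \emph{Katz-equivalent} if they are linked by finitely many Katz operations and twists by unitary local systems of rank one.

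By a \emph{variation} we mean a polarizable complex variation of Hodge structure. Let $j:X\hookrightarrow\PP^1$ be the inclusion.

\begin{definition}
An irreducible variation $\V$ on $X$ has \emph{level one} if the weight one Hodge structure $H^1(\PP^1,j_*\End\V)$ has only the types $(1,0)$ and $(0,1)$. The \emph{energy} of a variation is $e(\V)=\sum_p \operatorname{par-deg}F^p$, where $F^\bullet$ is the Hodge filtration on its Deligne extension.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\V$ be an irreducible complex local system on $X$. The following are equivalent.
\begin{enumerate}
\item $\V$ is Katz-equivalent to a unitary local system.
\item $\V$ underlies a variation of level one.
\item $\V$ underlies a variation, and has the least energy among all variations whose local monodromies lie in the closures of the conjugacy classes of those of $\V$.
\end{enumerate}
In (1), all parameters may be chosen in the group generated by the eigenvalues of the $A_i$.
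\end{theorem}

The group $H^1(\PP^1,j_*\End\V)$ is the tangent space to the relative character variety at $\V$. It vanishes precisely when $\V$ is rigid.

Semisimple conjugacy classes $C_1,\dots,C_n\subset\operatorname{GL}_r(\CC)$ are \emph{generic} if, for $0<k<r$, no choice of $k$ eigenvalues from each $C_i$ has total product $1$.

\begin{corollary}\label{cor:generic}
Let $C_1,\dots,C_n$ be generic semisimple conjugacy classes with eigenvalues in $S^1$, and suppose their relative character variety $Y$ is non-empty. Then a sequence of Katz operations and twists identifies $Y$, equivariantly for the pure braid group, with a moduli space of irreducible local systems with fixed local monodromy that has unitary points. The unitary points correspond to the variations of level one in $Y$.
\end{corollary}

For finite groups we obtain the following criterion. Here $K$ is a number field.

\begin{corollary}\label{cor:finite}
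Let $N\in\{4,6\}$. Let $\V$ be an absolutely irreducible $\mathscr{O}_K$-local system on $X$ whose local eigenvalues are $N$-th roots of unity. Then $\V$ arises from a local system with finite monodromy by Katz operations and twists with parameters in $\mu_N$ if and only if all Galois conjugates of $\V$ underlie variations of level one.
\end{corollary}

In particular such a $\V$ is of geometric origin, as Simpson's motivicity conjecture predicts, however long its Hodge filtration is.

Now suppose that $D$ is generic, i.e.~defines the generic point of $\mathscr{M}_{0,n,\mathbb{Q}}$, and that $\V$ is of geometric origin. As in \cite{LLL}, $\V$ spreads out to the total space $\mathscr{C}^\circ$ of a versal family of punctured lines, and so has finite braid group orbit. Each Galois conjugate of $\V$ has a period map from the universal cover of $\mathscr{C}^\circ$ to a flag variety of $\operatorname{GL}_r$. We say $\V$ is of \emph{pullback type} if, on a dense Zariski-open subset of $\mathscr{C}^\circ$, its projectivization is pulled back from a curve.

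\begin{theorem}\label{thm:orbits}
Let $D$ be generic, and let $\V$ be an irreducible local system of geometric origin on $X$. Suppose that either
\begin{enumerate}
\item the period map of each Galois conjugate of $\V$ is constant or generically submersive, or
\item $\V$ has Zariski-dense monodromy in $\operatorname{SL}_3(\CC)$ and is not of pullback type.
\end{enumerate}
Then every Galois conjugate of $\V$ is Katz-equivalent to a unitary local system. If moreover the local eigenvalues all lie in $\mu_4$, or all lie in $\mu_6$, then $\V$ is Katz-equivalent to a local system with finite monodromy.
\end{theorem}

\begin{remark}
Hypothesis (1) always holds in rank two. In higher rank some hypothesis is needed. The symmetric square of the example in \cite[\S5.8.4]{LLL} has unipotent local monodromy and Hodge bundles $\mathscr{O}(1),\mathscr{O},\mathscr{O}(-1)$. As $H^1(\mathscr{O}(-2))\neq 0$, it does not have level one, so it is not Katz-equivalent to any unitary local system.
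\end{remark}

\begin{remark}
We do not classify all finite orbits in higher rank. For general eigenvalues, the operations given by Theorem~\ref{thm:main} may depend on the Galois conjugate. This is why our statements about finite groups are limited to $N\in\{4,6\}$.
\end{remark}

\subsection{Previous work}

\subsubsection{Finite orbits}
The classification in rank two was completed by Bronstein and Maret \cite{BM}. In rank three, Bronstein, Le Fils and Maret \cite{BLM} study fixed points with values in $\operatorname{PU}(2,1)$. The implication (2)$\Rightarrow$(1) of Theorem~\ref{thm:main} in rank two is essentially \cite[Propositions 4.2.1 and 4.3.1]{LLL}, where one explicit convolution suffices. The idea that variations of type $(1,1,1)$ come from curves is used by Langer and Simpson \cite{LS}.

\subsubsection{Compact components}
Deroin and Tholozan \cite{DT} found compact components in genus zero character varieties of $\operatorname{PSL}_2(\mathbb{R})$, and Tholozan and Toulisse \cite{TT} found analogues for $\operatorname{SU}(p,q)$. Wu \cite{wu} explained these examples by introducing \emph{minimal energy} local systems, which are our variations of level one. He showed that they exist for generic elliptic classes and form compact components. He also showed that they are unitary in positive genus, but need not be so in genus zero. By Corollary~\ref{cor:generic}, middle convolution accounts for all of his non-unitary components.

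\subsubsection{Quivers}
We use the description of Katz operations by a Weyl group, due to Crawley-Boevey and Shaw \cite{CBS}, and the formulas of Dettweiler and Sabbah \cite{DS} for their effect on Hodge data. Our arguments with general sheaves follow Schofield \cite{schofield} and Crawley-Boevey \cite{CB}. The analysis of walls is modeled on the work of Derksen and Weyman \cite{DW11}, who describe faces of cones of weights for quivers and refine them to exceptional sequences. Lemma~\ref{lem:rigid-factors} is a form of the rigidity behind Fulton's conjecture; compare \cite{BKR}.

\subsection{Sketch of proof}
Fix the multiplicities of the local eigenvalues, and let the eigenvalues vary in a compact torus. Unitary local systems exist on a union of polytopes. We show that finitely many Katz transforms of such polytopes cover the torus, away from finitely many walls (Theorem~\ref{thm:cover}).

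The problem is to get past a facet of a polytope. There the general parabolic bundle breaks into two pieces. If one piece is rigid, reflection in its class gives a polytope on the other side. If neither is rigid, we show that one piece is built from an exceptional sequence, and use the Coxeter element of that sequence.

We also show that a Katz operation changes the energy by an explicit continuous function of the eigenvalues (Proposition~\ref{prop:energy}). Since unitarity means energy zero, we can then pass from very general eigenvalues to special ones, where Jordan blocks appear.

\subsection{Notation}
We work over $\CC$. A \emph{very general} sheaf of a given class is one outside a suitable countable union of proper closed substacks. A sheaf is a \emph{brick} if its endomorphisms are scalar, and is \emph{rigid} if it has no self-extensions.

\section{Middle convolution and energy}

\subsection{The Weyl group}\label{ss:weyl}
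Fix $\ell\geq 2$. Let $L$ be the lattice of integer $n\times\ell$ matrices $\alpha=(m_{ij})$ whose rows all have the same sum, denoted $\rk\alpha$. Set
$$(\alpha,\alpha')=\sum_{i,j}m_{ij}m'_{ij}-(n-2)\rk\alpha\rk\alpha'.$$
Write $\epsilon_{ij}$ for the matrix units. A \emph{leg root} is an element $\epsilon_{ik}-\epsilon_{ij}$ with $j<k$. The vectors $e_0=\sum_i\epsilon_{i1}$ and $e_{ij}=\epsilon_{i,j+1}-\epsilon_{ij}$ form a basis of $L$. They are the simple roots of a star-shaped graph, with Weyl group $W$ and simple reflections $s_v$. The $s_v$ with $v\neq0$ permute entries within rows.

A \emph{type} is a matrix $\xi=(\xi_{ij})\in(S^1)^{n\times\ell}$. A local system has type $\xi$ if $\prod_j(A_i-\xi_{ij})=0$ for all $i$. Its \emph{class} in $L$ is then given by
$$m_{ij}=\rk\prod_{k<j}(A_i-\xi_{ik})-\rk\prod_{k\leq j}(A_i-\xi_{ik}).$$
The local eigenvalues of a variation lie in $S^1$, so every variation has a type once $\ell$ is large. Let $\Irr(\alpha,\xi)$ be the space of irreducible local systems of type $\xi$ and class $\alpha$.

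A type defines a character $\xi(\alpha)=\prod\xi_{ij}^{m_{ij}}$ of $L$. Types with the same character differ by a rank one twist, and we identify them. Thus $W$ acts on types. If $\Irr(\alpha,\xi)\neq\emptyset$, then $\xi$ lies in $T_\alpha=\{\xi:\xi(\alpha)=1\}$. We call $\xi\in T_\alpha$ \emph{very general} if $\xi(\beta)=1$ only for $\beta\in\mathbb{Q}\alpha$.

\begin{proposition}[\cite{katz,CBS,DS}]\label{prop:katz}
Let $\V\in\Irr(\alpha,\xi)$, and let $v$ be a vertex.
\begin{enumerate}
\item Suppose $\xi(e_v)\neq1$. If $\rk s_v\alpha>0$, there is an isomorphism $s_v:\Irr(\alpha,\xi)\to\Irr(s_v\alpha,s_v\xi)$, which preserves variations. For $v\neq0$ it only reorders the type. For $v=0$ it is the Katz operation with $\xi_i=\xi_{i1}$. If $\rk s_v\alpha\leq0$, then $\V$ has rank one and $s_v\alpha$ is a leg root.
\item If $\rk\V\geq2$ and $(\alpha,e_v)>0$, then $\xi(e_v)\neq1$.
\item $\dim H^1(\PP^1,j_*\End\V)=2-(\alpha,\alpha)$.
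\end{enumerate}
\end{proposition}

Call $\alpha\neq0$ \emph{antidominant} if its entries are non-negative and $(\alpha,e_v)\leq0$ for all $v$. Call a step $\gamma\mapsto s_v\gamma$ \emph{descending} if $(\gamma,e_v)>0$. By (2), we may apply descending steps to an irreducible local system until it has rank one or antidominant class.

In the first case the local system is rigid and its class is a real root; this is Katz's theorem. In the second case its class lies in $W\alpha$ with $\alpha$ antidominant, and we call such a class \emph{imaginary}. Since $w\alpha-\alpha$ is a sum of simple roots for all $w\in W$, an imaginary class has positive rank. Its entries are non-negative, because after a permutation any entry is the coefficient of a simple root.

\subsection{The change in energy}
We have $e(\V)=\sum_p p\cdot\operatorname{par-deg}\gr^p_F$. If $\V$ is irreducible, its associated Higgs bundle is stable of degree zero \cite{simpson}, so every proper non-zero $F^p$ has positive degree. Hence $e(\V)\geq0$, with equality if and only if $\V$ is unitary. Unitary rank one twists do not change the energy.

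For $a,b\in[0,1]$ put
$$\psi(e^{-2\pi ia},e^{-2\pi ib})=\min\{ab,(1-a)(1-b)\}.$$
Put $c_v=0$ for $v\neq0$, and
$$c_0(\alpha,\xi)=\sum_{i,j}m_{ij}\,\psi(\xi_{ij}/\xi_{i1},\lambda)-\rk\alpha\cdot\psi(\lambda^{-1},\lambda),\qquad\lambda=\xi(e_0).$$
Then $c_v(\alpha,\xi)$ is linear in $\alpha$, continuous in $\xi$, and zero when $\xi(e_v)=1$.

\begin{proposition}\label{prop:energy}
Let $\V\in\Irr(\alpha,\xi)$ be a variation, and suppose $\xi(e_v)\neq1$ and $\rk s_v\alpha>0$. Then $e(s_v\V)=e(\V)+c_v(\alpha,\xi)$.
\end{proposition}

\begin{proof}
We may assume $v=0$. Say that the eigenvalue $e^{-2\pi ia}$, with $0\leq a<1$, has weight $a$. The variation $M=\V\otimes\mathbb{L}^{-1}$ has scalar monodromy $\lambda$ at $\infty$, of some weight $b>0$.

Let $h,\delta\in\mathbb{Z}[t^{\pm1}]$ be the generating functions of the ranks and degrees of the bundles $\gr^p_F$ of $M$. Let $\mu_a$ be the generating function of the Hodge numbers of the vanishing cycles of weight $a$, summed over $D$. The parabolic degrees have generating function $d=\delta+bh+\sum_a a\mu_a$. So $d(1)=0$ and $e(M)=d'(1)$.

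Use tildes for the invariants of $MC_\lambda(M)$, which has weight $1-b$ at $\infty$. By \cite[Proposition 2.3.3 and Theorem 3.1.2]{DS},
$$\tilde h=(t-1)\delta-h+\mu_0+t\sum_{a>0}\mu_a,\qquad \tilde\delta=\delta+h-\mu_0-t\sum_{0<a<1-b}\mu_a,$$
$$\tilde\mu_b=\mu_0,\qquad\tilde\mu_{a+b}=t\mu_a\quad(0<a<1-b),\qquad\tilde\mu_{a+b-1}=\mu_a\quad(a>1-b).$$
Substituting gives
$$\tilde d-d=(t-1)\Big((1-b)\delta+\sum_a\min\{a,1-b\}\mu_a\Big).$$
Differentiate at $t=1$ and use $d(1)=0$ to eliminate $\delta(1)$. The energy changes by
$$\sum_a\big(\min\{a,1-b\}-a(1-b)\big)\mu_a(1)-b(1-b)\rk\V=c_0(\alpha,\xi).\qedhere$$
\end{proof}

\subsection{Reducible variations}

\begin{definition}
A \emph{Hodge datum} for $(\alpha,\xi)$ is a finite list of irreducible variations of type $\xi$ and of leg roots $\beta$ with $\xi(\beta)=1$, whose classes sum to $\alpha$. Its energy is the sum of the energies of the variations in the list.
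\end{definition}

Suppose $\V\in\Irr(\alpha,\xi)$. By the rank criterion for closures of conjugacy classes, the direct sums of the variations in Hodge data for $(\alpha,\xi)$ are exactly the competitors of $\V$ in Theorem~\ref{thm:main}(3).

\begin{lemma}\label{lem:transport}
Suppose that $\xi(e_v)\neq1$ or $(\alpha,e_v)\leq0$. Then a Hodge datum for $(\alpha,\xi)$ of energy $e$ gives one for $(s_v\alpha,s_v\xi)$ of energy $e+c_v(\alpha,\xi)$. A non-rigid member $\V$ is replaced by $s_v\V$ if $\xi(e_v)\neq1$, and is kept otherwise.
\end{lemma}

\begin{proof}
If $\xi(e_v)=1$, then $s_v\xi=\xi$ and $c_v=0$. Add to the list $-(\alpha,e_v)$ members of class $e_v$. These are leg roots if $v\neq0$, and copies of the rank one local system with monodromies $\xi_{i1}$ if $v=0$.

If $\xi(e_v)\neq1$, then by linearity of $c_v$ we may treat each member separately. Variations are handled by Proposition~\ref{prop:energy}, except for those of rank one that turn into leg roots. For these $c_0=0$.

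A leg root $\beta$ with $\xi(\beta)=1$ also has $c_v(\beta,\xi)=0$. Its reflection is a leg root, unless $v=0$ and $\beta=\epsilon_{ik}-\epsilon_{i1}$. In that case $s_0\beta=\beta+e_0$ is the class of a rank one local system, possibly plus a leg root on which $s_0\xi$ is trivial.
\end{proof}

\begin{corollary}\label{cor:13}
In Theorem~\ref{thm:main}, (1) implies (3).
\end{corollary}

\begin{proof}
Unitary local systems satisfy (3). Any Katz operation is $s_0$ for a suitable type. It preserves (3) by Proposition~\ref{prop:energy} and by Lemma~\ref{lem:transport} applied to its inverse.
\end{proof}

\section{Parabolic sheaves and Higgs bundles}

\subsection{General sheaves}
Let $\mathbb{X}$ be the weighted projective line with weight $\ell$ at each $x_i$. Its coherent sheaves form a hereditary category with Serre duality $\Ext^1(E,F)^\vee=\Hom(F,E\otimes\omega)$ \cite{GL87}. A bundle on $\mathbb{X}$ is a bundle on $\PP^1$ with a decreasing flag of $\ell$ steps at each $x_i$, whose graded pieces have dimensions $m_{ij}\geq0$.

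The Grothendieck group is $\widehat L=\mathbb{Z}\,\pt\oplus L$, where the first coordinate is the degree of the underlying sheaf on $\PP^1$. The Euler form $\eu{E}{F}=\dim\Hom(E,F)-\dim\Ext^1(E,F)$ has symmetrization $(\ ,\ )$, and $\eu{E}{\pt}=-\eu{\pt}{E}=\rk E$. If $U\in\widehat L$ lifts a real root, the reflection $s_U(x)=x-(x,U)U$ lifts an element of $W$.

The stack of sheaves of a given class is smooth and irreducible. So is the stack of filtered sheaves whose graded pieces have given classes. We use the following standard facts about the proper forgetful map between these stacks; see \cite{schofield,CB}.
\begin{enumerate}
\item[(G1)] If a very general sheaf has a chain of subsheaves of given classes, so does every sheaf of its class.
\item[(G2)] Suppose $\Ext^1(G_a,G_b)=0$ for $a<b$. Then a very general sheaf of class $\sum[G_a]$ has an increasing filtration whose graded pieces are very general of classes $[G_1],[G_2],\dots$.
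\item[(G3)] If $E$ is very general, then $\Ext^1(F,E/F)=0$ for every subsheaf $F$. In particular $\eu{F}{E/F}\geq0$.
\end{enumerate}
Indeed, (G1) is properness. The cokernel of the differential at $F\subset E$ is $\Ext^1(F,E/F)$. This gives (G2), and by generic smoothness it gives (G3).

\subsection{Weights}\label{ss:weights}
A \emph{weight} is a homomorphism $\theta:\widehat L\to\mathbb{R}$ with $\theta(\pt)=1$. It has the form $\theta=\deg+\sum a_{ij}m_{ij}$, and it defines a type $\xi_\theta=e^{-2\pi i\theta}$. The weights positive on all non-zero torsion sheaves form the \emph{alcove} $a_{i1}<\dots<a_{i\ell}<a_{i1}+1$. If $\hat\gamma$ lifts $\gamma\in L\setminus\{0\}$, the affine space $\Theta_{\hat\gamma}$ of weights vanishing on $\hat\gamma$ is a covering space of one component of $T_\gamma$.

A sheaf $E$ is \emph{$\theta$-semistable} if $\theta(E)=0$ and $\theta(F)\leq0$ for all subsheaves $F$, saturated or not. These sheaves form an abelian category $\mathscr{S}_\theta$ of finite length, whose simple objects we call \emph{$\theta$-stable}. The subsheaves of $E$ have finitely many classes in $L$. Hence if $E\in\mathscr{S}_{\theta_0}$ and $\theta\in\Theta_{[E]}$ is near $\theta_0$, then $\theta$-stability of $E$ can be tested on its subobjects in $\mathscr{S}_{\theta_0}$.

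We say $\theta$ is \emph{adapted} to a bundle $E$ if it is positive on all non-zero torsion quotients of $E$. This condition is open and convex, and it holds if $E$ is $\theta$-stable. It implies that, for each $i$, the $a_{ij}$ with $m_{ij}\neq0$ increase strictly and differ by less than $1$. So they are parabolic weights in the usual sense.

By \cite{MS}, a $\theta$-stable bundle therefore corresponds to an irreducible unitary local system, with eigenvalues $\xi_\theta$ and multiplicities $m_{ij}$. By \S\ref{ss:weyl}, its class lifts a real root if it is rigid, and an imaginary class otherwise. A stable torsion sheaf has length less than $\ell$, is rigid, and also lifts a real root.

\begin{lemma}\label{lem:JH}
Let $E$ be a very general sheaf which is $\theta$-semistable, and let $U_1,\dots,U_s$ be its distinct simple factors in $\mathscr{S}_\theta$.
\begin{enumerate}
\item They can be numbered so that $\Ext^1(U_i,U_j)=0$ for $i>j$.
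\item Each non-rigid $U_i$ has multiplicity one.
\item If $i\neq j$ and $[U_i],[U_j]$ span the same ray, then $U_i,U_j$ are non-rigid and have no extensions in either direction.
\item The distinct rays $\mathbb{R}_{>0}[U_i]$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Draw an arrow $i\to j$ if $i\neq j$ and $\Ext^1(U_i,U_j)\neq0$. Suppose there is an oriented cycle. Let $G_0$ be the direct sum of the $U_i$ on it, and let $G$ be very general of class $[G_0]$. By (G1), a proper non-zero subobject $F\subset G$ has the class of a partial sum of $G_0$. Some arrow leaves this partial sum, so $\eu{F}{G/F}<0$, contrary to (G3). Thus $G$ is stable. Replacing the factors of $G_0$ by $G$ gives a semistable sheaf of class $[E]$ of smaller length than $E$. This contradicts (G1).

(2) By (1), $E$ has a filtration with isotypic layers, with $U_s$ at the bottom. If $U_i$ occurs more than once, refine the filtration by a subobject $F$ that cuts the $U_i$-layer in two. Then $\Hom(F,E/F)\neq0$, so $\eu{F}{E/F}>0$ by (G3). But $\eu{F}{E/F}$ is a positive multiple of $\eu{U_i}{U_i}$. So $U_i$ is rigid.

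(3) We have $\eu{U_i}{U_j}=\eu{U_j}{U_i}$, and one of these vanishes by (1). So both vanish, and so do $\eu{U_i}{U_i}$ and $\eu{U_j}{U_j}$.

(4) Let $k_i\geq0$ be integers. By (1) and (G2), a very general sheaf of class $\sum k_i[U_i]$ is filtered by very general sheaves of classes $k_i[U_i]$. By (G1), the simple factors of the $i$-th of these have classes on the ray of $U_i$. So the class $\sum k_i[U_i]$ determines the contribution of each ray to this sum.
\end{proof}

\subsection{Higgs bundles}
A Higgs bundle is a bundle $E$ on $\mathbb{X}$ with a map $\phi:E\to E\otimes\omega$. In other words, $\phi$ is a logarithmic Higgs field whose residues move each step of the flag into the next. Stability is tested on $\phi$-invariant subsheaves. A Higgs bundle is \emph{graded} if $E=\bigoplus E^p$ and $\phi$ has degree $-1$. Its deformation complex is then the sum of the complexes
$$C^k=\big[\mathscr{E}nd^k(E)\xrightarrow{[\phi,\,\cdot\,]}\mathscr{E}nd^{k-1}(E)\otimes\omega\big].$$
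We say $(E,\phi)$ has level one if $\mathbb{H}^1(C^k)=0$ for $k<0$. This condition does not involve any weight.

For adapted $\theta$, Simpson's correspondence \cite{simpson} matches $\theta$-stable Higgs bundles with irreducible local systems whose local monodromy is semisimple, with eigenvalues $\xi_\theta$ and multiplicities $m_{ij}$. Graded Higgs bundles correspond to variations. Jordan blocks are accommodated as follows.

\begin{lemma}\label{lem:dictionary}
Let $\V\in\Irr(\gamma,\xi)$ be a variation. After reordering the type, there exist a weight $\theta$ in the closed alcove with $\xi_\theta=\xi$, and a $\theta$-stable graded Higgs bundle $(E,\phi)$ whose class lifts $\gamma$, such that
$$e(\V)=\sum_p p\,\theta(E^p),\qquad\gr^k_FH^1(\PP^1,j_*\End\V)=\mathbb{H}^1(C^k).$$
In particular, $\V$ has level one if and only if $(E,\phi)$ does.
\end{lemma}

\begin{proof}
Order each row of $\xi$ by increasing weight in $[0,1)$, and take the associated graded of the Deligne extension. On the piece of each parabolic weight at $x_i$, the residue of $\phi$ is a nilpotent operator $N$ with the Jordan type of the local monodromy \cite{simpson}. Refine the flag by the images of the powers of $N$. This gives a graded Higgs bundle on $\mathbb{X}$ with the right class and energy.

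Invariant subsheaves of smaller rank have $\theta<0$, by Simpson's theorem. A proper invariant subsheaf of full rank with $\theta=0$ would give a simple torsion Higgs quotient of $E$ with $\theta=0$. There is none, because $N$ maps each step of the refined flag onto the next.

The associated graded of Zucker's complex computes $\gr_FH^1(\PP^1,j_*\End\V)$; see \cite[\S2.3]{DS}. Its first term consists of endomorphisms preserving the unrefined flags. Its second term consists of logarithmic forms with values in the first, whose graded residues lie in the image of $\operatorname{ad}N$. It contains $\bigoplus C^k$, and the quotient is a sum of complexes
$$\mathfrak{g}/\mathfrak{p}\xrightarrow{\operatorname{ad}N}[N,\mathfrak{g}]/\mathfrak{n}.$$
Here $\mathfrak{g}$ is the endomorphism algebra of a weight piece, $\mathfrak{p}$ is the stabilizer of its refined flag, and $\mathfrak{n}$ is the nilradical of $\mathfrak{p}$. These complexes are acyclic, since $\mathfrak{g}^N\subset\mathfrak{p}$ and $[N,\mathfrak{p}]=\mathfrak{n}$. The last assertion follows from Hodge symmetry, as $\End\V$ is real.
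\end{proof}

\begin{proposition}\label{prop:32}
In Theorem~\ref{thm:main}, (3) implies (2).
\end{proposition}

\begin{proof}
Take $(E,\phi)$ and $\theta$ from Lemma~\ref{lem:dictionary}, and suppose $0\neq\kappa\in\mathbb{H}^1(C^k)$ with $k<0$. By stability and duality, $\mathbb{H}^0(C^i)=\mathbb{H}^2(C^i)=0$ for $i<0$. So $\kappa$ integrates, in finitely many steps, to a Higgs bundle $(E',\phi')$ with an increasing filtration $G_\bullet$ such that $\phi'G_q\subset G_{q-1}\otimes\omega$ and $\gr^GE'=E$. As $\kappa\neq0$, no splitting of $G_\bullet$ makes $E'$ a graded Higgs bundle.

Following \cite{simpson-iterated}, consider decreasing filtrations $F^\bullet$ of $E'$ by subbundles with $\phi'F^p\subset F^{p-1}\otimes\omega$, and choose one maximizing $\sum_p\theta(F^p)$. A maximum exists, because a repeated term is $\phi'$-invariant, so has $\theta\leq0$ and may be dropped.

The Higgs bundle $\gr_FE'$ is semistable. Otherwise it has a graded invariant subbundle $\bigoplus H^p$ with $\theta>0$, and replacing each $F^{p+1}$ by the preimage of $H^p$ in $F^p$ increases the sum. The stable factors of $\gr_FE'$ define a variation $\V'$ of energy $\sum_p\theta(F^p)$. Since the residues lower the refined flags, the local monodromies of $\V'$ lie in the closures of the classes of those of $\V$.

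Now $F^\bullet$ induces filtrations on the $E^q=\gr^G_qE'$. The subsheaves $E_i=\bigoplus_qF^{q+i}E^q$ of $E$ are $\phi$-invariant, so
$$e(\V')-e(\V)=\sum_{p,q}(p-q)\,\theta(\gr^p_FE^q)=\sum_i\theta(E_i)\leq0.$$
Equality would force each $E_i$ to be $0$ or $E$. Then a shift of $F^\bullet$ would be opposite to $G_\bullet$, and $\phi'$ would have degree $-1$ for the resulting splitting. Hence $e(\V')<e(\V)$, and (3) fails.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\gamma$ be imaginary and $\xi\in T_\gamma$ very general. All variations of level one in $\Irr(\gamma,\xi)$ have the same energy.
\end{lemma}

\begin{proof}
A non-empty $\operatorname{GL}_r$-character variety of $X$ with prescribed semisimple local monodromy is irreducible. For generic classes this is \cite[Theorem 5.1.1]{HLRV}. In general it is a theorem of Shu \cite{shu}, which we need only when $\gamma$ is divisible. So $\Irr(\gamma,\xi)$ is connected. It is homeomorphic to a moduli space of stable Higgs bundles \cite{BiBo}, which is a smooth variety \cite{yokogawa}, and hence is irreducible.

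Variations are the fixed points of the action of $\mathbb{G}_m$ scaling $\phi$, and $\mathbb{H}^1(C^k)$ is the weight $k$ part of the tangent space. So a fixed component of level one has an open attracting set \cite{BB}. There is thus at most one such component. The energy is constant on it, since the classes $[E^p]$ are constant up to a shift of the grading.
\end{proof}

\section{Varying the eigenvalues}

\subsection{Specialization}
For an imaginary class $\gamma$, set
$$P_\gamma=\{\xi\in T_\gamma:\Irr(\gamma,\xi)\text{ contains a unitary local system}\},\qquad\Omega(\gamma)=\bigcup_{w\in W}w^{-1}P_{w\gamma}.$$
These sets are open. Indeed, at an irreducible tuple, multiplication from a product of unitary conjugacy classes to $\operatorname{SU}(r)$ is a submersion.

Suppose $\xi_\theta$ is very general and some sheaf whose class lifts $\gamma$ is $\theta$-stable. Then a general sheaf of that class is a $\theta$-stable bundle, so $\xi_\theta\in P_\gamma$. We use this below without comment.

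Fix a sequence of descending steps from $\gamma$ to an antidominant class $\alpha=w_0\gamma$. Let $\Omega_h(\gamma)$ be the union of the sets $(ww_0)^{-1}P_{w\alpha}$ over all $w$ of length at most $h$. This union is finite, and $\Omega(\gamma)=\bigcup_h\Omega_h(\gamma)$.

\begin{lemma}\label{lem:special}
Let $\V\in\Irr(\gamma,\xi)$ be a variation. Suppose there are very general $\xi_k\in\Omega_h(\gamma)$ and variations $\V_k\in\Irr(\gamma,\xi_k)$ of level one, with $\xi_k\to\xi$ and $e(\V_k)\to e(\V)$. Then a sequence of the operations $s_v$ carries $\V$ to a unitary local system, and $\xi\in\Omega_h(\gamma)$.
\end{lemma}

\begin{proof}
After passing to a subsequence, $ww_0\xi_k\in P_{w\alpha}$ for a single $w$ of length at most $h$. Consider the descending sequence followed by a reduced word for $w$. Let $c(\zeta)$ be the sum of the terms $c_v$ along this sequence, starting from $(\gamma,\zeta)$. It is a continuous function of $\zeta$.

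As $\xi_k$ is very general, Proposition~\ref{prop:energy} applies at every step. Running the sequence backwards from a unitary local system gives a variation in $\Irr(\gamma,\xi_k)$ of energy $-c(\xi_k)$. It has level one, by Corollary~\ref{cor:13} and Proposition~\ref{prop:32}. So $e(\V_k)=-c(\xi_k)$ by Lemma~\ref{lem:unique}. In the limit, $e(\V)+c(\xi)=0$.

Now apply Lemma~\ref{lem:transport} along the sequence, starting from the Hodge datum consisting of $\V$ alone. The descending steps are allowed by Proposition~\ref{prop:katz}(2). At each later step the current class pairs non-positively with $e_v$, because $\alpha$ is antidominant and the word is reduced. The final datum has energy zero, so all the variations in it are unitary. One of them is obtained from $\V$ by the descending sequence followed by a subword of the word for $w$.
\end{proof}

\subsection{Propagation}

\begin{proposition}\label{prop:propagate}
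Let $(E,\phi)$ be a graded Higgs bundle of level one, whose class $\hat\gamma$ lifts an imaginary class $\gamma$. Let $R\subset\Theta_{\hat\gamma}$ be the set of adapted weights for which it is stable. If $\xi_\theta\in\Omega(\gamma)$ for one $\theta\in R$, then finitely many of the sets $w^{-1}P_{w\gamma}$ cover $\{\xi_\theta:\theta\in R\}$.
\end{proposition}

\begin{proof}
The set $R$ is open and convex. Let $\pi\in W$ be a permutation moving the zero entries in each row of $\gamma$ to the end. Each $\theta\in R$ gives a variation $\V_\theta\in\Irr(\pi\gamma,\pi\xi_\theta)$ of level one, whose energy $\sum p\,\theta(E^p)$ is continuous in $\theta$. The set $\{\theta\in R:\pi\xi_\theta\in\Omega_h(\pi\gamma)\}$ is open, and it is non-empty for large $h$. By Lemma~\ref{lem:special} it is also closed in $R$. So it is all of $R$.
\end{proof}

\section{Wall-crossing}

\subsection{The covering theorem}
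Let $\hat\alpha\in\widehat L$ lift an antidominant class $\alpha$, and let $T$ be the corresponding component of $T_\alpha$. Throughout this section we assume that
\begin{equation}\label{eq:kostov}
\hat\alpha\text{ is indivisible if }(\alpha,\alpha)=0.
\end{equation}

\begin{theorem}\label{thm:cover}
There is an $h$ such that $\Omega_h(\alpha)$ contains every very general point of $T$.
\end{theorem}

Remove from $T$ the hypersurfaces $\xi(\beta)=1$, where $\beta\notin\mathbb{Q}\alpha$ either is a leg root or satisfies $0\leq\beta\leq\alpha$ entrywise. The remainder has finitely many components, which we call \emph{chambers}. A chamber is \emph{good} if it meets $\Omega(\alpha)$.

\begin{lemma}\label{lem:chamber}
A good chamber $C$ is contained in some $\Omega_h(\alpha)$.
\end{lemma}

\begin{proof}
Choose a very general $\xi\in C\cap\Omega(\alpha)$. Some $\V\in\Irr(\alpha,\xi)$ is Katz-equivalent to a unitary local system, and so has level one. Take $(E,\phi)$ and $\theta$ from Lemma~\ref{lem:dictionary}. After the same reordering, any path in $C$ starting at $\xi$ lifts to a path of weights starting at $\theta$. By the definition of chambers, this lift stays in the alcove, and the value of the weight on an invariant subbundle cannot change sign along it. So $(E,\phi)$ remains stable, and Proposition~\ref{prop:propagate} applies.
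\end{proof}

\begin{lemma}\label{lem:start}
Some chamber is good.
\end{lemma}

\begin{proof}
We use Schofield's canonical weight $\theta=(\eu{\hat\alpha}{\cdot}-\eu{\cdot}{\hat\alpha})/(2\rk\alpha)$. It suffices to show that a very general bundle $E$ of class $\hat\alpha$ is $\theta$-stable. The weight $\theta$ is non-negative on torsion sheaves and positive on non-zero torsion quotients of $E$. So we need only consider a proper non-zero subbundle $F$. With $G=E/F$, (G3) gives
$$2\rk\alpha\cdot\theta(F)=(F,G)-2\eu{F}{G}\leq(F,G).$$
Write $\alpha=\sum\alpha_ve_v$, and write the class of $F$ in $L$ as $\sum t_v\alpha_ve_v$ with $0\leq t_v\leq1$. Kac's identity reads
$$(F,G)=\sum_v(\alpha,e_v)\,\alpha_vt_v(1-t_v)-\sum_{\text{edges }uv}\alpha_u\alpha_v(t_u-t_v)^2\leq0.$$
If $\theta(F)=0$, then $t_v$ is a constant $t\in(0,1)$ on the support of $\alpha$, and $(\alpha,\alpha)=\eu{F}{G}=0$. Writing $[F]=t\hat\alpha+x\,\pt$, we find $\eu{F}{G}=-x\rk\alpha$. So $[F]=t\hat\alpha$, contrary to \eqref{eq:kostov}.
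\end{proof}

Theorem~\ref{thm:cover} follows from these two lemmas and the next proposition, whose proof occupies the rest of the section.

\begin{proposition}\label{prop:cross}
If a chamber $C'$ shares a facet with a good chamber $C$, then $C'$ is good.
\end{proposition}

\subsection{The structure of a wall}
Choose $\xi_0$ on the common facet such that $\{\beta:\xi_0(\beta)=1\}$ has rank two. By Lemma~\ref{lem:chamber}, there are very general $\xi_k\in C$ tending to $\xi_0$, and a single $w$, with $w\xi_k\in P_{w\alpha}$. Compose $w$ with a permutation and pass to a subsequence. We may then assume $w\xi_k=\xi_{\theta_k}$, where the $\theta_k$ lie in the alcove, vanish on a fixed lift $\hat\gamma$ of $\gamma=w\alpha$, and converge to a weight $\theta_0$.

The kernel of $\theta_0$ has rank two. The weights vanishing on it form a hyperplane in $\Theta_{\hat\gamma}$, with the $\theta_k$ on one side. We must find weights $\theta$ on the \emph{far side}, close to $\theta_0$, with $\xi_\theta\in\Omega(\gamma)$.

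A very general bundle $E$ of class $\hat\gamma$ is $\theta_k$-stable, hence $\theta_0$-semistable. If it is $\theta_0$-stable, then it is stable on the far side and we are done. Assume it is not. Its simple factors are not all proportional to $\hat\gamma$, so by Lemma~\ref{lem:JH}(4) they span exactly two rays.

Write $\hat\gamma=a+b$ accordingly. By Lemma~\ref{lem:JH}(1) we may assume $\eu{a}{b}=0$. There is then an exact sequence
$$0\to A\to E\to B\to0,\qquad[A]=a,\quad[B]=b.$$
It does not split, so $\eu{b}{a}<0$. The far side is given by $\theta(a)>0$. By Lemma~\ref{lem:JH}(2) and (3), each of $A$ and $B$ is either a power of one rigid stable sheaf, or a direct sum of pairwise non-isomorphic non-rigid stable bundles. Denote their distinct summands by $A_s$ and $B_t$.

\subsection{Walls with a rigid piece}
Suppose $A$ or $B$ is a power of a rigid stable sheaf $U$. Let $Q$ be the bipartite quiver with $\dim\Ext^1(B_t,A_s)$ arrows from $t$ to $s$. Extensions of sums of the $B_t$ by sums of the $A_s$ correspond to representations of $Q$, and their subobjects in $\mathscr{S}_{\theta_0}$ correspond to subrepresentations.

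Let $\theta$ be a very general weight near $\theta_0$ on the far side. On the kernel of $\theta_0$, it is a negative multiple of $\theta_k$. So the transpose of the representation given by $E$ is a $\theta$-stable representation of the opposite quiver.

The vertex $U$ is a source or a sink, and every arrow meets it. Hence the Bernstein--Gelfand--Ponomarev reflection functor at $U$ turns this transpose into a representation of $Q$, which is stable for $\theta\circ s_U$. The corresponding sheaf has class $s_U\hat\gamma$. It is stable for $\theta\circ s_U$, because this weight is near $\theta_0\circ s_U=\theta_0$. Thus $s_U\xi_\theta\in P_{s_U\gamma}$, as required.

\subsection{Walls with no rigid piece}
Now suppose that all the $A_s$ and $B_t$ are non-rigid. Replace $A$ and $B$ by very general bundles of classes $a$ and $b$. By (G1), their subobjects in $\mathscr{S}_{\theta_0}$ have classes proportional to $a$ and $b$ respectively. By Lemma~\ref{lem:JH}, they are still sums of distinct non-rigid stable bundles.

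Consider the weight $\eta=-\eu{\cdot}{b}/\rk b$, which lies in the closed alcove. Any sheaf $G$ with $\RHom(G,B)=0$ is $\eta$-semistable, since $\Ext^1(F,B)=0$ for all $F\subset G$. For the same reason, $\RHom(\cdot,B)$ vanishes on the simple factors of $G$ in $\mathscr{S}_\eta$. This applies to $G=A$.

\begin{lemma}\label{lem:rigid-factors}
The simple factors of $A$ in $\mathscr{S}_\eta$ are rigid.
\end{lemma}

\begin{proof}
We first show that \emph{every} $G\in\mathscr{S}_{\theta_0}$ of class $a$ has $\RHom(G,B)=0$. If not, then as $\eu{a}{b}=0$ there is a surjection $G\to B_t$. Its kernel $G'$ satisfies $\eu{G'}{B_t}=-\eu{B_t}{B_t}\geq0$. Choose a stable deformation $B^\flat$ of $B_t$ that is not a factor of $G'$. Then $\Hom(G',B^\flat)=0$, and so $\Ext^1(G',B^\flat)=0$. By (G2), $A$ has a subsheaf of class $a-[B_t]$. This class is killed by $\theta_0$ and is not proportional to $a$, a contradiction.

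Choose a rational weight $\theta'\in\Theta_a$ in the alcove, close to $\theta_0$. The moduli space $M_{\theta'}$ of $\theta'$-semistable bundles of class $a$ is projective and irreducible, and it contains $A$. Its objects are $\theta_0$-semistable, so $\RHom(\cdot,B)$ vanishes on all of them.

Let $M_\eta$ be the moduli space of semistable parabolic bundles of class $a$ with weights $\eta$, where steps of the flags with equal weight are merged. Merging these steps does not affect $\RHom(\cdot,B)$. We obtain a dominant morphism $M_{\theta'}\to M_\eta$.

A power of the line bundle $\det\RHom(\cdot,B)^{-1}$ descends to an ample line bundle on the projective variety $M_\eta$ \cite{pauly,DHMT}. So the locus where its canonical section is non-zero, that is, where $\RHom(\cdot,B)=0$, is affine. Our morphism maps a connected projective variety into this locus. It is therefore constant, and $M_\eta$ is a point. A non-rigid simple factor of $A$ would be a stable bundle, and deforming it would give infinitely many points of $M_\eta$.
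\end{proof}

Number the distinct simple factors $U_1,\dots,U_k$ of $A$ in $\mathscr{S}_\eta$ as in Lemma~\ref{lem:JH}(1). We may list the torsion sheaves first, so that $U_k$ is a bundle. These sheaves form an exceptional sequence. Let $\mathscr{A}$ be the category they generate under extensions, and let
$$\mathscr{B}=\{Y:\RHom(U_i,Y)=0\text{ for all }i\}.$$
Then $A\in\mathscr{A}$, $B\in\mathscr{B}$, and $\widehat L=K_0(\mathscr{A})\oplus K_0(\mathscr{B})$. Each of $\mathscr{A}$ and $\mathscr{B}$ is equivalent to the category of representations of an acyclic quiver. For $\mathscr{B}$, this holds because the perpendicular category of an exceptional bundle has this form, by a theorem of H\"ubner and Lenzing (see \cite{meltzer}), and so do its further perpendicular categories \cite{GL91}.

Put $u=s_{U_k}\cdots s_{U_1}$, which lifts an element of $W$. For $x\in\widehat L$ and $y\in K_0(\mathscr{A})$, we have
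\begin{equation}\label{eq:coxeter}
ux-x\in K_0(\mathscr{A}),\qquad\eu{ux}{y}=-\eu{y}{x}.
\end{equation}
Indeed, if $x_j=s_{U_j}\cdots s_{U_1}x$, then $\eu{ux}{U_j}=\eu{x_j}{U_j}=-\eu{U_j}{x_{j-1}}=-\eu{U_j}{x}$. In particular,
\begin{equation}\label{eq:reversed}
\eu{ub}{ua}=0,\qquad\eu{ua}{ub}=(a,b)<0.
\end{equation}
So $u$ reverses the direction of the extensions between $a$ and $b$. We now find a weight at which this can be used.

For a class $x$, let $\Sigma(x)$ be the convex cone of all functionals on $\widehat L$, not necessarily normalized, for which some sheaf of class $x$ is semistable. A very general sheaf of class $x$ is semistable for all of them. The interior of $\Sigma(x)$ is taken in the space of functionals vanishing on $x$.

\begin{lemma}\label{lem:common}
There is a weight $\theta_*$ in the interior of both $\Sigma(a)$ and $\Sigma(b)$, such that $\theta_*\circ u^{-1}$ is in the interior of both $\Sigma(ua)$ and $\Sigma(ub)$.
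\end{lemma}

\begin{proof}
We use repeatedly that $\RHom(M,Y)=0$ implies $\eu{M}{\cdot}\in\Sigma([Y])$ and $-\eu{\cdot}{Y}\in\Sigma([M])$.

First work in the quiver category $\mathscr{A}$. The $A_s$ are bricks with proportional classes. By \cite[Theorem 6.1]{schofield}, general representations of these classes are stable for the canonical weight of $a$. So $A$ is semistable in $\mathscr{A}$ for an open cone of functionals vanishing on $a$. By \cite{king} and \cite[Theorem 1]{DW00}, each integral functional in this cone has a positive multiple that agrees, on the support of $a$, with $\eu{M}{\cdot}$ for some $M\in\mathscr{A}$ with $\RHom(M,A)=0$. The projectives at vertices outside the support also satisfy this vanishing.

We thus obtain finitely many $M_i\in\mathscr{A}$ with $\RHom(M_i,A)=0$, whose classes span the hyperplane $\eu{\cdot}{a}=0$ in $K_0(\mathscr{A})_\mathbb{Q}$. Their sum $M$ involves every simple object of $\mathscr{A}$. Otherwise $a$ would be proportional to the class of an indecomposable injective, whereas $\eu{a}{a}\leq0$.

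The dual argument gives $N_j\in\mathscr{B}$ with $\RHom(B,N_j)=0$. Their classes span the hyperplane $\eu{b}{\cdot}=0$ in $K_0(\mathscr{B})_\mathbb{Q}$, and their sum $N$ involves every simple object of $\mathscr{B}$. Set
$$\theta_*=\eu{M}{\cdot}-\eu{\cdot}{N}.$$
As $\theta_*(\pt)=\rk M+\rk N>0$, it becomes a weight after rescaling. By \eqref{eq:coxeter},
$$\theta_*\circ u^{-1}=-\eu{\cdot}{M}-\eu{\cdot}{N}.$$

We next construct sheaves of classes $ua$ and $ub$. Let $A'=\tau^{-1}A$ be the inverse Auslander--Reiten translate of $A$ in $\mathscr{A}$. As $A$ has no injective summand, $A'$ has class $ua$ by \eqref{eq:coxeter}, and $\RHom(A',M_i)=0$ by Auslander--Reiten duality.

In the derived category, mutation through $\mathscr{A}$ is an equivalence from the right orthogonal of $\mathscr{A}$ to its left orthogonal. It does not change $\RHom(\cdot,N_j)$. It carries $B_t$ to an indecomposable object, hence to a shift of a sheaf, of class $u[B_t]$. This class is imaginary and so has positive rank, which forces the shift to be even. Undoing the shifts and summing over $t$, we get a sheaf $B'$ of class $ub$ with $\RHom(B',\mathscr{A})=0$ and $\RHom(B',N_j)=0$.

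The four cones therefore contain the following functionals:
$$
\begin{array}{lll}
\Sigma(a):&\phantom{-}\eu{M_i}{\cdot},&-\eu{\cdot}{Y}\text{ for }Y\text{ simple in }\mathscr{B};\\[2pt]
\Sigma(b):&-\eu{\cdot}{N_j},&\phantom{-}\eu{Y}{\cdot}\text{ for }Y\text{ simple in }\mathscr{A};\\[2pt]
\Sigma(ua):&-\eu{\cdot}{M_i},&-\eu{\cdot}{Y}\text{ for }Y\text{ simple in }\mathscr{B};\\[2pt]
\Sigma(ub):&-\eu{\cdot}{N_j},&-\eu{\cdot}{Y}\text{ for }Y\text{ simple in }\mathscr{A}.
\end{array}
$$
Each row spans a hyperplane. The functional $\theta_*$ is a strictly positive combination of the entries of each of the first two rows. The same holds for $\theta_*\circ u^{-1}$ and each of the last two rows.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:cross}]
Let $A'$ and $B'$ now be very general of classes $ua$ and $ub$. They are semistable for $\theta_*\circ u^{-1}$. As this weight is interior to both cones, their simple factors are proportional to $ua$ and $ub$ respectively. By Lemma~\ref{lem:JH}, each is a direct sum of distinct stable sheaves. Likewise, the $A_s$ and $B_t$ are $\theta_*$-stable.

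By \eqref{eq:reversed}, there is an extension $0\to B'\to E'\to A'\to0$ whose component for each pair of summands is non-zero. A subobject of $E'$ involving any summand of $A'$ contains all of $B'$. So $E'$ is stable for $\theta\circ u^{-1}$ whenever $\theta\in\Theta_{\hat\gamma}$ is near $\theta_*$ and $\theta(a)>0$. For very general such $\theta$, we conclude that $\xi_\theta\in\Omega(\gamma)$.

It remains to return from $\theta_*$ to $\theta_0$. By Serre duality, $\Hom(A_s,B_t\otimes\omega)\neq0$ for all $s,t$. Choose $\phi:A\to B\otimes\omega$ with all components non-zero. Then $(A\oplus B,\phi)$ is a graded Higgs bundle of class $\hat\gamma$. It has level one, because $\mathbb{H}^1(C^{-1})=\Ext^1(A,B)=0$.

An invariant partial sum containing some $A_s$ contains all of $B$. Hence every $\theta\in\Theta_{\hat\gamma}$ with $\theta(a)>0$, close to either $\theta_*$ or $\theta_0$, is adapted and makes this Higgs bundle stable. By Proposition~\ref{prop:propagate}, $\xi_\theta\in\Omega(\gamma)$ for all these weights. They include the far side near $\theta_0$, so $C'$ is good.
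\end{proof}

\section{Proofs of the main results}

\subsection{Unitary and finite monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:13} and Proposition~\ref{prop:32}, only (2)$\Rightarrow$(1) remains. Let $\V$ have level one. Choose a type $\xi$ for $\V$ whose entries are eigenvalues of the $A_i$, and let $\gamma$ be the class of $\V$. Any sequence of the operations $s_v$ can then be carried out with parameters in the group generated by these eigenvalues. If $\V$ is rigid, Katz's theorem reduces it to rank one. So assume that $\gamma$ is imaginary.

Take $(E,\phi)$ and $\theta$ from Lemma~\ref{lem:dictionary}, and put $\hat\gamma=[E]$. Choose weights $\theta_k\in\Theta_{\hat\gamma}$ in the alcove, tending to $\theta$, with $\xi_k=\xi_{\theta_k}$ very general. For large $k$, the Higgs bundle $(E,\phi)$ is $\theta_k$-stable. It defines variations $\V_k\in\Irr(\gamma,\xi_k)$ of level one, with $e(\V_k)\to e(\V)$.

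Let $\alpha=w_0\gamma$ be antidominant, and let $\hat\alpha$ be the lift corresponding to $\hat\gamma$. We check \eqref{eq:kostov}. If $(\alpha,\alpha)=0$, then $\alpha=m\alpha_1$, where $\alpha_1$ is the minimal imaginary root of an affine diagram. If $\hat\alpha$ were divisible, then $(w_0\xi_k)(\alpha_1)$ would have order less than $m$. Kostov \cite[Theorem 15]{kostov} proved that in this situation there is no irreducible local system with very general eigenvalues. This contradicts the existence of $\V_k$.

So Theorem~\ref{thm:cover} applies, and the $\xi_k$ all lie in one $\Omega_h(\gamma)$. Lemma~\ref{lem:special} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
By genericity, all points of $Y$ are irreducible. By \cite[Theorem 1.1]{wu}, $Y$ contains a variation of level one. Apply to all of $Y$ the operations that make this variation unitary. They are isomorphisms by Proposition~\ref{prop:katz}, and they commute with the pure braid group \cite{DR}. By Theorem~\ref{thm:main}, the points of level one are the variations of least energy. By Proposition~\ref{prop:energy}, these correspond to the variations of energy zero.
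\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If $\V$ arises from finite monodromy in the stated way, then so do its Galois conjugates. They have level one by Theorem~\ref{thm:main}.

Conversely, enlarge $K$ to contain $\mu_N$, and fix an embedding $\iota:K\to\CC$. Theorem~\ref{thm:main} gives operations with parameters in $\mu_N$ that carry $\V$ to a local system $\UU$ with $\UU_\iota$ unitary. These operations preserve integrality \cite[\S4.1]{LLL}.

Let $\sigma$ be another embedding that agrees with $\iota$ on $\mu_N$. Then $\V_\sigma$ and $\V_\iota$ have the same local conjugacy classes. Both satisfy Theorem~\ref{thm:main}(3), so they have the same energy. By Proposition~\ref{prop:energy}, $e(\UU_\sigma)=e(\UU_\iota)=0$. Since $\mathbb{Q}(\mu_N)$ is imaginary quadratic, every embedding of $K$ is such a $\sigma$ or the complex conjugate of one. Thus $\UU$ is integral and unitary at every embedding, so its monodromy is finite.
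\end{proof}

\subsection{Finite braid group orbits}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
By Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}, it suffices to show that each Galois conjugate of $\V$ has level one. By Theorem~\ref{thm:main}, we may check this on any fiber of the versal family $\mathscr{C}=\PP^1\times\mathscr{M}\to\mathscr{M}$. Let $\mathscr{D}=\mathscr{C}\setminus\mathscr{C}^\circ$. Fix a conjugate. If its period map is constant, then it is unitary and there is nothing to prove.

\textbf{Case (1).} Suppose the period map is generically submersive. By Griffiths transversality, the Deligne extension $\mathscr{E}$ has a single non-trivial Hodge subbundle $F$. On the fiber over a general $m\in\mathscr{M}$, the Higgs field gives a generically surjective map
$$\mathscr{T}:=T_{\mathscr{C}}(-\log\mathscr{D})|_{\PP^1}\longrightarrow\mathscr{H},$$
where $\mathscr{H}$ is the sheaf of parabolic homomorphisms $F\to\mathscr{E}/F$. Consider the sequence
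$$0\to T_{\PP^1}(-\mathscr{D}_m)\to\mathscr{T}\to\mathscr{O}\otimes T_m\mathscr{M}\to0.$$
Its connecting map is the Kodaira--Spencer map, which is surjective by versality. So $H^1(\mathscr{T})=0$, and hence $H^1(\mathscr{H})=0$. This group is $\gr_F^{-1}H^1(\PP^1,j_*\End\V)$, and there are no lower graded pieces. So the conjugate has level one.

\textbf{Case (2).} We show that hypothesis (1) holds. A non-unitary conjugate has Hodge numbers $(1,2)$, $(2,1)$ or $(1,1,1)$. Its smallest Hodge subbundle gives a non-constant equivariant map $p$ from the universal cover of $\mathscr{C}^\circ$ to a projective plane. In the first two cases $p$ is the period map. In the third, $p$ has generic rank one, by Griffiths transversality. So it suffices to show that $\V$ is of pullback type whenever $p$ has generic rank one.

Let $G=\operatorname{PGL}_3$. Near a general point $z$, the image of $p$ is a smooth germ of a plane curve. Let $J_k(z)$ be its $k$-jet, and let $Z_k$ be the Zariski closure of the set of these jets. The variety $Z_k$ is irreducible, and it is $G$-stable because the monodromy is Zariski-dense.

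Suppose that $G$ has a dense orbit in every $Z_k$, and choose $z$ with all the $J_k(z)$ in these orbits. Then for each $k$, some non-zero element of $\operatorname{Lie}G$ is tangent to the germ to order $k$. As $\operatorname{Lie}G$ is finite-dimensional, some non-zero element is tangent to all orders. By analytic continuation it is tangent to the whole image of $p$. The elements with this property form a non-zero proper subspace of $\operatorname{Lie}G$ that is invariant under the monodromy. This contradicts Zariski-density.

By Rosenlicht's theorem, some $Z_k$ therefore carries a non-constant $G$-invariant rational function $I$. The connection and the Hodge filtration are algebraic, so $I\circ J_k$ is a non-constant rational function on $\mathscr{C}^\circ$. It is constant along the fibers of $p$, which have codimension one. Hence a dense Zariski-open subset of $\mathscr{C}^\circ$ fibers over a curve, with connected fibers along which $p$ is locally constant. The projective monodromy of a fiber is a normal subgroup of a Zariski-dense subgroup of $G$, and it fixes a point of the plane. It is therefore trivial, and $\V$ is of pullback type.
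\end{proof}

\end{document}
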